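# The logarithmic Picard group in arbitrary dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Molcho and Wise constructed the logarithmic Picard group of a family of log curves. We construct it for projective, vertical, log smooth, saturated families of any relative dimension, over any locally noetherian fs base. It has a log smooth cover and finite diagonal, and it satisfies the valuative criterion of properness. Its identity component is a log abelian variety whenever the classical $\mathrm{Pic}^0$ is smooth, which is always the case in characteristic zero.

## 1. Introduction

Throughout, $S$ is a locally noetherian fs log scheme, and $f:X\to S$ is proper, log smooth, saturated and vertical, with geometrically connected fibres of dimension $n\ge1$. We assume that $f$ is projective étale locally on $S$. This is automatic for $n=1$.

### Previous results

For $n=1$, Molcho and Wise [MW] define $\mathrm{LogPic}(X/S)$ using $M_X^{\rm gp}$-torsors of *bounded monodromy*. They prove that it has a log smooth cover and finite diagonal, that it is log smooth with proper components, and that its degree zero part is a log abelian variety. Holmes, Molcho, Orecchia and Poiret [HMOP] proved a Néron mapping property for it. The introduction of [MW] leaves open the case $n>1$, including the definition of bounded monodromy.

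For $n>1$, the best results I know are the following.

* Olsson [Ol2] proved representability of a log Picard functor for morphisms of semistable type. He holds the log structure of the base fixed, and the resulting functor is not proper in general.
* Kajiwara, Kato and Nakayama [KKN1] constructed *complex analytic* log Picard varieties under a Hodge-theoretic hypothesis on $f$. Beyond log smooth bases, Fujisawa and Nakayama verified this hypothesis for bases of log rank at most one [FN1] and for semistable $f$ [FN2]. For the general case see [FN2, Remark 3.2].
* Kajiwara, Kato and Nakayama [KKN4] recently constructed the dual of a polarizable log abelian variety.
* Over a non-archimedean field there are rigid analytic analogues, due to Hartl and Lütkebohmert [HL] and to Li [Li].

### New results

**Definition 1.1.** A *contact order* on an fs log scheme $V$ is a morphism of schemes $g:Z\to V$ together with a homomorphism $w:g^{-1}\overline M_V\to\mathbb N_Z$. A class $\alpha\in H^1(V,\overline M_V^{\rm gp})$ is *bounded* if $w_*g^{-1}\alpha=0$ in $H^1(Z,\mathbb Z)$ for every contact order. An $M_V^{\rm gp}$-torsor is *bounded* if its induced $\overline M_V^{\rm gp}$-torsor is.

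Boundedness is clearly preserved by pullback. Let $\mathrm{LogPic}$ be the étale sheaf on fs log schemes $T$ over $S$ associated with
$$T\mapsto\{L\in H^1(X_T,M^{\rm gp}_{X_T}) : L\text{ is bounded on every geometric fibre}\}.$$
A class on a geometric fibre $X_t$ is *algebraically trivial* if it lies in the image of
$$\mathrm{Pic}^0(X_t)\oplus\big(H^1(X_t,\mathbb Z)\otimes M_t^{\rm gp}\big).$$
Let $\mathrm{LogPic}^0\subset\mathrm{LogPic}$ consist of the fibrewise algebraically trivial sections. For $n=1$ these are the sheaves of [MW], by Lemma 3.3 and [MW, §4.6].

**Main Theorem.**

1. $\mathrm{LogPic}$ contains $\mathrm{Pic}^\tau_{X/S}$. Its diagonal is representable by finite morphisms. It admits a representable, log smooth surjection from a log scheme locally of finite type over $S$. It is log smooth over $S$ if $H^2(X_s,\mathcal O)=0$ for all $s$.
2. $\mathrm{LogPic}$ and $\mathrm{LogPic}^0$ satisfy the valuative criterion of properness (Corollary 5.3).
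3. For every geometric log point $t$ over $S$, the group $\mathrm{LogPic}(t)/\mathrm{LogPic}^0(t)$ is finitely generated.
4. Let $T$ be a log regular log scheme over $S$, and let $T^\circ$ be the locus where its log structure is trivial. Then $\mathrm{LogPic}(T)=\mathrm{Pic}_{X/S}(T^\circ)$.
5. Suppose that $\mathrm{Pic}_{X/S}$ is smooth along its zero section. This holds if $S$ is a $\mathbb Q$-scheme, or if $H^2(X_s,\mathcal O)=0$ for all $s$. Then $\mathrm{LogPic}^0$ is open and closed in $\mathrm{LogPic}$, and it is a **log abelian variety** in the sense of [KKN2], with semiabelian part $\mathrm{Pic}^0_{X/S}$.

In particular, in case 5, $\mathrm{LogPic}^0$ is log smooth and locally has proper models [KKN3].

The theorem is algebraic, and it assumes neither semistability nor any bound on the log rank of $S$. The smoothness hypothesis in part 5 cannot be dropped, since smooth surfaces in characteristic $p$ can have non-reduced Picard schemes. Projectivity is also needed (Remark 4.3). For $n>1$, I do not prove that the components other than the identity component are quasi-compact over $S$.

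The proof has three ingredients. Bounded classes are described by toric Weil divisors (§3). The Hodge index theorem produces a full lattice of periods (§4). A local calculation extends torsors over discrete valuation rings (§5). The case of curves from [MW] is used as an input.

## 2. Conventions and standard facts

Log schemes are fs and cohomology is étale. Geometric points have algebraically closed fields and carry the induced log structure. A *geometric log point over $S$* is a geometric point of some $T\to S$.

On $X_T$ write $M=M_{X_T}$, and put $E=(f^*M_T)^{\rm gp}$ and $\overline E=f^{-1}\overline M_T^{\rm gp}$. There are exact sequences
$$0\to\mathcal O^*\to E\to\overline E\to0,\qquad 0\to E\to M^{\rm gp}\to\mathcal R\to0, \tag{2.1}$$
the second of which defines $\mathcal R$.

**(A) Local structure** ([Og, I.4, IV.3, IV.4], [Ts]). The morphism $f$ is flat, with reduced Cohen–Macaulay geometric fibres. The scheme underlying $X_T$ is the ordinary fibre product. The sheaf $\mathcal R$ is constructible, has free stalks, and commutes with every base change.

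Let $x$ be a geometric point over $t$, and put $Q=\overline M_x$ and $P=\overline M_{T,t}$. Then $Q$ is a free $P$-set, and étale locally at $x$ there is a strict smooth morphism
$$X_T\to T\times_{\operatorname{Spec}\mathbb Z[P]}\operatorname{Spec}\mathbb Z[Q]. \tag{2.2}$$
Call the rank of $\mathcal R_x$ the *rank of $x$*. In a geometric fibre, the points of rank $i$ form a smooth stratum of pure codimension $i$. In rank $0$ the map $f$ is strict and smooth, so $f$ has sections étale locally. In rank $1$, $Q=P\oplus_{\mathbb N}\mathbb N^2$ is the monoid of a node.

Every geometric log point receives a map from the standard log point ($P=\mathbb N$) with the same field. Over the standard log point, the dual cone of $Q$ is the cone over a polytope $\Delta_x$. Its $i$-dimensional faces correspond to the local strata of rank $i$, and $\mathcal R_x$ is the group of integral affine functions on $\Delta_x$ modulo constants. Saturatedness is equivalent to all vertices of all $\Delta_x$ being lattice points.

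**(B) Étale sheaves.** Proper pushforward of sheaves of sets commutes with base change (SGA4 XII 5.1). In particular, a section over a geometric fibre extends over an étale neighbourhood in the base.

For any scheme $Z$, the group $H^1(Z,\mathbb Z)$ injects into $H^1(Z,\mathbb R)$, because locally constant $\mathbb R/\mathbb Z$-valued functions lift to $\mathbb R$. It is therefore torsion-free. It vanishes if $Z$ is normal and noetherian.

**(C) Picard functors.** $\mathrm{Pic}_{X/S}$ is an algebraic space locally of finite type, and its zero section is an immersion [BLR, §8.3]. The Weil restriction to $T$ of a $\mathbb G_m$-gerbe on $X_T$ is an algebraic stack locally of finite presentation [HR, Theorem 1.3].

For a projective scheme over an algebraically closed field, $\mathrm{NS}$ is finitely generated, and its torsion subgroup consists of the numerically trivial classes. We use the Hodge index theorem in the following form (SGA6 XIII §7, [Kl]). On an integral projective variety of dimension $n\ge2$ with $H$ ample, $c\cdot H^{n-1}=0$ implies $c^2\cdot H^{n-2}\le0$, with equality only if $c$ is numerically trivial.

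**(D) Log regular schemes.** Let $V$ be log regular, with trivial locus $j:V^\circ\to V$. Then $V$ is normal, and so are the local closed subschemes defined by prime ideals of the stalks of $M_V$. Moreover $M_V^{\rm gp}=j_*\mathcal O^*$, and any log scheme log smooth over $V$ is log regular [Ka]. The class group of a local log regular ring equals that of its monoid (Gabber–Ramero; see [Is]). Hence $R^1j_*\mathcal O^*=0$.

**Lemma 2.1.** Let $V$ be proper over an algebraically closed field, and let $\mathcal F$ be a constructible sheaf of $\mathbb Z$-modules with free stalks. Then $H^0(V,\mathcal F)$ and $H^1(V,\mathcal F)$ are finitely generated, and are unchanged by extension of the algebraically closed field.

*Proof.* For any constructible sheaf, $H^0$ embeds in a finite product of stalks, and it is invariant under field extension by (B).

Stratify $V$ so that $\mathcal F$ becomes constant on finite étale covers of normal strata. Normalizing the closures of the strata in these covers embeds $\mathcal F$ in a finite sum $\mathcal I$ of sheaves $\pi_*\mathbb Z$, with $\pi$ finite and with normal source. Since $H^1(\mathcal I)=0$, we have $H^1(\mathcal F)=\operatorname{coker}(H^0(\mathcal I)\to H^0(\mathcal I/\mathcal F))$. ∎

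## 3. Bounded monodromy

Consider the contact orders on $V$ for which every section $m$ of $M_V$ with $w(m)>0$ pulls back to the zero function. They are represented by an algebraic space $\mathrm{Ev}(V)$, a variant of the evaluation space of [ACGM]. Indeed, in a chart with sharp monoid $Q$,
$$\mathrm{Ev}(V)=\coprod_{w\in\operatorname{Hom}(Q,\mathbb N)}\{q=0\text{ for all }q\in Q\text{ with }w(q)>0\}.$$
Every contact order with reduced source is pulled back from $\mathrm{Ev}(V)$. Nilpotents do not affect étale cohomology, so boundedness can be tested on $\mathrm{Ev}(V)$.

Let $V^{(1)}\subset\mathrm{Ev}(V)$ be the open and closed part where $w$ is the primitive generator of an extremal ray of $\operatorname{Hom}(Q,\mathbb N)$. This is independent of the chart, since localizing $Q$ replaces its dual cone by a face. The map $\nu:V^{(1)}\to V$ is finite.

Put $\mathcal W=\nu_*\mathbb Z$. This is the sheaf of toric Weil divisors, and it commutes with strict base change. Evaluation on rays gives an injection $\overline M_V^{\rm gp}\to\mathcal W$.

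**Lemma 3.1.** A class $\alpha$ is bounded if and only if its image in $H^1(V,\mathcal W)=H^1(V^{(1)},\mathbb Z)$ is zero.

*Proof.* Necessity is clear. Conversely, let $(g,w)$ be a contact order. Locally write $w=\sum c_\rho\rho$, where $\rho$ runs over the primitive ray generators and the $c_\rho\ge0$ are real. Choose the unique such expression that minimizes $\sum c_\rho^2$.

Only rays of the smallest face containing $w$ can occur. So the coefficients are compatible with localization, and $g$ maps into the locus indexed by $\rho$ whenever $c_\rho>0$. They therefore define a homomorphism $g^{-1}\mathcal W\to\mathbb R$ extending $w$. Thus $w_*g^{-1}\alpha$ dies in $H^1(Z,\mathbb R)$, and it is zero by (B). ∎

**Lemma 3.2.** Let $t$ be a geometric point of a log scheme $T$ over $S$.

(a) If $\alpha\in H^1(X_T,\overline M^{\rm gp})$ is bounded on $X_t$, then it is bounded over an étale neighbourhood of $t$.

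(b) Every bounded class on $X_t$ extends over an étale neighbourhood of $t$.

(c) Every $\beta\in H^1(X_t,\overline E)$ whose image in $H^1(X_t,\overline M^{\rm gp})$ is bounded extends over an étale neighbourhood of $t$.

*Proof.* (a) The induced $\mathcal W$-torsor has a section on $X_t$, and this section extends by (B).

(b) By Lemma 3.1 the class is the boundary of a section of $\mathcal W/\overline M^{\rm gp}$. This section extends by (B).

(c) Extend the image of $\beta$ using (b). The class $\beta$ is given by a section over $X_t$ of the induced $\mathcal R$-torsor, and this section extends too. ∎

We call $\beta$ *bounded* in the situation of (c). By (a) and the usual limit arguments, every section of $\mathrm{LogPic}$ is locally pulled back from a log scheme of finite type over $S$.

**Lemma 3.3.** For a log curve $C$ over a geometric log point, Definition 1.1 is the bounded monodromy condition of [MW].

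*Proof.* Let $P$ be the monoid of the point and $\Gamma$ the dual graph, with edge lengths $\ell_e\in P\setminus0$. Since $H^1(C,\mathcal R)=0$, a given class comes from some $\beta\in\operatorname{Hom}(H_1(\Gamma),P^{\rm gp})$.

For $u:P\to\mathbb N$, the part of $\mathrm{Ev}(C)$ where $w|_P=u$ consists of isolated points and the partial normalization of $C$ at the nodes with $u(\ell_e)>0$. So the class is bounded if and only if $u(\beta(\gamma))=0$ whenever $u$ kills the length $\ell(\gamma)$ of the cycle $\gamma$.

This says that $\beta(\gamma)$ lies in the group of the face generated by $\ell(\gamma)$. Equivalently, $-N\ell(\gamma)\le\beta(\gamma)\le N\ell(\gamma)$ for some $N$, which is the condition of [MW]. ∎

## 4. The period lattice

### Curve sections

A *curve section* is an intersection $C\subset X$ of $n-1$ relatively very ample divisors which, with the induced log structure, is a log curve over $S$. For $n=1$ we take $C=X$.

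On a geometric fibre, general members of any $n-1$ very ample systems give a curve section. Indeed, by Bertini their intersection avoids the points of rank at least $2$ and is transverse to the other strata, so it is log smooth by (2.2). Lifting the equations and using (2.2) again shows that curve sections exist étale locally on $S$.

**Lemma 4.1.** Let $C$ be a curve section and $t$ a geometric log point over $S$.

(a) $C_t$ is connected, and $H^1(X_t,\mathbb Z)\to H^1(C_t,\mathbb Z)$ is injective with torsion-free cokernel.

(b) $H^0(X_t,\mathcal R)\to H^0(C_t,\mathcal R)$ is injective.

(c) Locally on $S$, one can choose $C$ so that every $\mathrm{Pic}^0_{X_t}\to\mathrm{Pic}^0_{C_t}$ has finite kernel. In particular $(\mathrm{Pic}^0_{X_t})_{\rm red}$ is semiabelian.

*Proof.* (a) A connected finite étale cover of $X_t$ is projective and Cohen–Macaulay. The preimage of $C_t$ in it is connected, by repeated use of the Enriques–Severi–Zariski lemma. So restriction is injective on $H^1(-,\mathbb Z/m)$, and hence on its subgroup $H^1(-,\mathbb Z)/m$, for every $m$. The groups $H^1(-,\mathbb Z)$ are lattices, so (a) follows.

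(b) The curve $C_t$ meets the closure of each component of the rank one stratum, and contains no point of higher rank. So it meets each such component. A section vanishing on $C_t$ therefore vanishes at all points of rank one. After passing to the standard log point, its germ at any $x$ is an affine function on $\Delta_x$ that is constant along every edge. Such a function is constant.

(c) Choose a very ample $H$ with $H^j(X_t,H^{-j})=0$ for $1\le j\le n-1$. This is possible by Serre duality and semicontinuity. Cut out $C$ by sections of $H$. The Koszul complex shows that $H^1(X_t,\mathcal O)\to H^1(C_t,\mathcal O)$ is injective, so the kernel is finite. Finally, $\mathrm{Pic}^0_{C_t}$ is semiabelian. ∎

### Periods

Let $t$ be a geometric log point with monoid $P$, and put $\Lambda_t=\operatorname{Hom}(H^1(X_t,\mathbb Z),\mathbb Z)$. A splitting of $M_t^{\rm gp}$ gives
$$H^1(X_t,E)=\mathrm{Pic}(X_t)\oplus\operatorname{Hom}(\Lambda_t,P^{\rm gp}).$$
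Changing the splitting changes the first component by an element of the image of the torus $\operatorname{Hom}(\Lambda_t,\mathbb G_m)$, which lies in $\mathrm{Pic}^0$. So there is a canonical, functorial map
$$\mathrm{cl}:H^1(X_t,E)\to\mathrm{NS}(X_t).$$
Denote its kernel by $H^1(X_t,E)^0$.

An $M^{\rm gp}$-torsor is algebraically trivial exactly when it has a reduction to $E$ with $\mathrm{cl}=0$. Reductions are sections of the induced $\mathcal R$-torsor. So algebraic triviality is preserved and reflected by maps of geometric log points.

Let $\delta:H^0(X_t,\mathcal R)\to H^1(X_t,E)$ send a section to its torsor of lifts. Put $c=\mathrm{cl}\circ\delta$, and let $\partial y\in\operatorname{Hom}(\Lambda_t,P^{\rm gp})$ be the second component of $\delta y$. Define the *period lattice* and its pairing with $\Lambda_t$ by
$$Y_t=\ker c,\qquad \langle\lambda,y\rangle=(\partial y)(\lambda).$$
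The lattices $Y_t$ and $\Lambda_t$ are unchanged by maps of geometric log points.

For a curve these objects are explicit (compare [MW, §§4.6–4.8]). At a node $e$, let $p_e,q_e$ be the two points of the normalization. Choose log coordinates $z_e,z'_e$ on the corresponding branches, with $z_ez'_e=\varpi_e\in M_t$ of class $\ell_e$. Write a section of $\mathcal R$ as $y=\sum y_e[z_e]$, and put $D_y=\sum y_e(q_e-p_e)$. Then
$$\delta y\text{ is }\mathcal O(D_y)\text{ on the normalization, glued by }z_e^{y_e}\mapsto\varpi_e^{y_e}(z'_e)^{-y_e}. \tag{4.1}$$
Thus $c(y)$ is the multidegree of $D_y$, and its total degree is zero. Moreover $Y=\Lambda=H_1(\Gamma)$, with $\langle\gamma,y\rangle=\sum\gamma_ey_e\ell_e$.

In general, a curve section with dual graph $\Gamma_t$ gives, by Lemma 4.1, a map
$$\phi:Y_t\hookrightarrow H_1(\Gamma_t)\twoheadrightarrow\Lambda_t,\qquad\langle\phi y,y'\rangle=\sum_e y_ey'_e\ell_e. \tag{4.2}$$

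**Theorem 4.2.** The map $\phi$ is injective with finite cokernel. The form $\langle\phi y,y'\rangle$ is symmetric, and $\langle\phi y,y\rangle\in P\setminus0$ for $y\ne0$. In particular, the pairing $\Lambda_t\times Y_t\to P^{\rm gp}$ is nondegenerate on both sides.

*Proof.* By (4.2), it remains only to show that $\operatorname{rk}Y_t\ge\dim H^1(X_t,\mathbb Q)$. We may assume that $n\ge2$ and that $t$ is the standard log point. Write $X=X_t$. We use the Hodge index theorem, as in the classical theory of semistable surfaces.

*Step 1: all $\Delta_x$ are simplices.* Here $X^{(1)}$ is the normalization of $X$, and $\overline M^{\rm gp}_{\mathbb Q}=\mathcal W_{\mathbb Q}$. So $H^1(X,\overline M^{\rm gp}_{\mathbb Q})=0$. If $(X_v)_{v\in I}$ are the irreducible components, we get an exact sequence
$$\mathbb Q^I\xrightarrow{d}H^0(X,\mathcal R)_{\mathbb Q}\xrightarrow{\partial}H^1(X,\mathbb Q)\to0.$$

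Take a curve section cut out by a very ample $H$. By Lemma 4.1(b), the form $(y,y')=\sum y_ey'_e\ell_e$ is positive definite on $H^0(X,\mathcal R)_{\mathbb Q}$. The orthogonal complement of the image of $d$ has dimension $\dim H^1(X,\mathbb Q)$. So it suffices to show that $c(y)$ is numerically trivial for each $y$ in this complement.

Regard $a\in\mathbb Q^I$ as a locally constant function on the normalization of the curve. Then $(da)_e=(a(q_e)-a(p_e))/\ell_e$. By (4.1),
$$0=(y,da)=\sum_e y_e\big(a(q_e)-a(p_e)\big)=\sum_v a_v\,\big(c(y)\cdot H^{n-1}\cdot X_v\big).$$
Hence $c(y)\cdot H^{n-1}\cdot X_v=0$ for every $v$.

Next, $c(y)\cdot H_1\cdots H_{n-1}\cdot X=0$ for all very ample $H_i$, because $c(y)$ has total degree zero on every curve section. By multilinearity, the same holds for arbitrary classes $H_i$. In particular,
$$\sum_v c(y)^2\cdot H^{n-2}\cdot X_v=0.$$
By the Hodge index theorem each term is at most zero, so each term is zero. The equality case shows that $c(y)$ is numerically trivial on every $X_v$.

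*Step 2: the general case.* Base change along multiplication by $m$ on $\mathbb N$ dilates the polytopes by $m$. So we may assume that the barycentres of all their faces are lattice points.

Barycentric subdivision is compatible with faces and automorphisms, and is a sequence of star subdivisions. It defines a projective log modification $\tau:X'\to X$ (cf. [ACMW, §4]). The fibres of $\tau$ are connected, so $H^1(X,\mathbb Q)$ injects into $H^1(X',\mathbb Q)$. By (A), $X'$ is saturated, so Step 1 applies to it. Let $y'$ be a period of $X'$. We show that it descends to a section of $\mathcal R$ on $X$.

For a closed point $x$, the fibre $\tau^{-1}(x)$ is the central fibre of a toric modification. At each of its torus-fixed points, the stalk of $\mathcal R_{X'}$ is $\mathcal R_x$. Consider the invariant $\mathbb P^1$ of an interior wall, with coordinate $b\in Q^{\rm gp}$. The germs $y_1,y_2$ of $y'$ at its two fixed points satisfy $y_1-y_2=rb$ for some integer $r$.

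Since $y_2$ lifts to $M^{\rm gp}_{X,x}$, on this curve we have $\delta y'=\delta(y'-y_2)$. This torsor is generated by $b^r$ near the first fixed point and by $1$ elsewhere, so it has degree $\pm r$. Since $c(y')=0$, we get $r=0$.

Any two maximal cells are joined by a chain of interior walls. So $y'$ has the same germ $y_x\in\mathcal R_x$ at all fixed points. Every orbit in the fibre has a fixed point in its closure, so $y'=y_x$ on the whole fibre. By (B), $y'$ lies in the subsheaf $\mathcal R\subset\tau_*\mathcal R_{X'}$.

Thus $y'=\tau^*y$. Since $\tau$ is surjective, $c(y)$ is numerically trivial, and a positive multiple of $y$ lies in $Y_t$. This gives the required inequality of ranks. ∎

**Remark 4.3.** Glue two disjoint sections of the Hirzebruch surface $\mathbb F_1$ to each other. Their normal bundles are dual, so the resulting proper surface is vertical, saturated and log smooth over the standard log point. It is the familiar degeneration of a Hopf surface. Here $\Lambda=\mathbb Z$, but $c$ sends a generator of $H^0(\mathcal R)=\mathbb Z$ to a class whose pullback to $\mathbb F_1$ is a fibre of the ruling. So $Y=0$, and properness alone does not suffice.

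**Consequences.** By Theorem 4.2, $\delta$ is injective on every geometric fibre. Since $f_*\mathcal O^*=\mathcal O^*$ and the fibres are connected, (2.1) gives $f_*M^{\rm gp}=f_*E=M_T^{\rm gp}$ and exact sequences
$$0\to f_*\mathcal R\xrightarrow{\delta}R^1f_*E\to R^1f_*M^{\rm gp}\to R^1f_*\mathcal R,\tag{4.3}$$
$$0\to\mathrm{Pic}_{X/S}\to R^1f_*E\to R^1f_*\overline E.\tag{4.4}$$

Suppose that a section of $\mathrm{Pic}^\tau$ dies in $\mathrm{LogPic}$. Then it equals $\delta y$, where $\partial y=0$ and $c(y)$ is torsion on each fibre. Theorem 4.2 gives $y=0$. So $\mathrm{Pic}^\tau\subset\mathrm{LogPic}$.

The quotient of $H^1(X_t,M^{\rm gp})$ by the algebraically trivial classes is an extension of a subgroup of $H^1(X_t,\mathcal R)$ by a quotient of $\mathrm{NS}(X_t)$. With Lemma 2.1, this proves **part 3**.

**Lemma 4.4.** A class $\beta\in H^1(X_t,\overline E)=\operatorname{Hom}(\Lambda_t,P^{\rm gp})$ is bounded if and only if
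$$\text{for each }\lambda\in\Lambda_t\text{ there are }y,y'\in Y_t\text{ with }\langle\lambda,y\rangle\le\beta(\lambda)\le\langle\lambda,y'\rangle. \tag{4.5}$$

*Proof.* If $\beta$ is bounded, so is its restriction to a curve section. Write $m\lambda=\phi y$ with $m>0$. By Lemma 3.3 and (4.2), there is an $N$ with
$$-N\langle\phi y,y\rangle\le\beta(\phi y)\le N\langle\phi y,y\rangle.$$
Since $P$ is saturated, we may divide by $m$. This gives (4.5).

Conversely, assume (4.5) and let $(g,w)$ be a contact order. Decomposing its source, we may assume that $u=w|_P$ is constant. By (4.5), $u\beta$ vanishes on the common kernel of the forms $u\partial y$, for $y\in Y_t$. So $m\,u\beta=u\partial y$ in $H^1(X_t,\mathbb Z)$ for some $m>0$ and some $y$.

Now $g^*(u\partial y)=0$, because $\partial y$ dies in $H^1(X_t,\overline M^{\rm gp})$. By torsion-freeness $g^*(u\beta)=0$, as required. ∎

## 5. Extension over a discrete valuation ring

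Let $\mathfrak o$ be a complete discrete valuation ring with algebraically closed residue field $k$, fraction field $K$ and uniformizer $\pi$. Let $\eta$ be $\operatorname{Spec}K$ with a split log structure $K^*\times P_\eta$, where $P_\eta$ is sharp and fs. Any fs log structure on $K$ takes this form after a finite extension.

A *model* is an fs monoid $P$ with
$$\mathbb N\times P_\eta\subset P\subset\{(a,p)\in\mathbb Z\times P_\eta: p\ne0\text{ or }a\ge0\}.$$
Put $\epsilon=(1,0)$. Sending $\epsilon$ to $\pi$ and $P\setminus\mathbb N\epsilon$ to $0$ makes $\operatorname{Spec}\mathfrak o$ a log scheme $T_P$, with generic point $\eta$ and closed point $t$.

The models form a filtered system. Their union gives the maximal extension of $M_\eta$ used in the valuative criterion of [MW, §2.2.5]. Suppose we are given a morphism $\eta\to S$ and an extension of its underlying map to $\operatorname{Spec}\mathfrak o$. These data extend uniquely to $T_P\to S$ for all large $P$. Fix such a $T=T_P$, and let $j:X_\eta\to X_T$ be the inclusion.

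**Lemma 5.1.** We have $j_*M^{\rm gp}=M^{\rm gp}$ and $R^1j_*M^{\rm gp}=R^1j_*E=0$.

*Proof.* Let $Z$ be the strict localization of $X_T$ at a point $x$ of the closed fibre, with chart $Q$ as in (2.2). It is essentially smooth over $B=\mathfrak o\otimes_{\mathbb Z[P]}\mathbb Z[Q]$. The basis $Q_0$ of the free $P$-set $Q$ is an $\mathfrak o$-basis of $B$.

Let $\Phi$ be the set of faces $F$ of $Q$ with $F\cap P=\mathbb N\epsilon$. The elements of $Q$ that are invertible at a given point of $Z_\eta$ form such a face. This defines a map $Z_\eta\to\Phi$. The set $\Phi$ is nonempty by flatness and is closed under intersection, so it has a least element $F_0$.

For $F\in\Phi$, let $Z_F\subset Z$ be defined by $Q\setminus F$. It is essentially smooth over $\mathfrak o[F]/(\epsilon-\pi)$. So it is log regular for the chart $F$, and in particular normal and integral. The fibre of $Z_\eta\to\Phi$ over $F$ is its trivial locus $Z_F^\circ$. Every $Z_F$ contains the generic point $\xi$ of $Z_{F_0}$.

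*Step 1: characteristic sheaves.* Give $\Phi$ the topology whose open sets are the upward closed sets. On $Z_\eta$, the sheaves $\overline M^{\rm gp}$ and $\overline E$ are pulled back from $\Phi$.

For any sheaf $\mathcal F$ pulled back from $\Phi$, the map $H^0(Z_\eta,\mathcal F)\to\mathcal F_{F_0}$ is bijective. It is surjective because $F_0$ is the least element. It is injective because the strata are irreducible and contain $\xi$ in their closures. So $H^0$ is exact on such sheaves.

If $\mathcal F$ has finitely generated free stalks, embed it in the sum of the constant sheaves $\mathcal F_F$ on the normal schemes $Z_{F,\eta}$. This sum has no $H^1$, so $H^1(Z_\eta,\mathcal F)=0$. Thus
$$H^0(Z_\eta,\overline M^{\rm gp})=Q^{\rm gp}/F_0^{\rm gp},\qquad H^1(Z_\eta,\overline M^{\rm gp})=H^1(Z_\eta,\overline E)=0.$$

*Step 2: units and line bundles.* For a nonempty downward closed subset $\Psi\subset\Phi$, let $Z_\Psi$ be the union of the $Z_F$ with $F\in\Psi$. Its ideal comes from the span in $B$ of $Q_0\setminus\bigcup_{F\in\Psi}F$. Hence $Z_\Psi$ is flat over $\mathfrak o$, and $\Psi\mapsto Z_\Psi$ respects scheme-theoretic unions and intersections. Also $Z_\Phi=Z$, since $Z$ is reduced and $Z_\eta$ is dense. We claim that
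$$\mathcal O(Z_{\Psi,\eta})^*=\mathcal O(Z_\Psi)^*\times F_0^{\rm gp},\qquad\mathrm{Pic}(Z_{\Psi,\eta})=0. \tag{5.1}$$

Suppose first that $Z_\Psi=Z_F$. By (D), $\mathcal O(Z_F^\circ)^*=\mathcal O(Z_F)^*\times F^{\rm gp}$ and $\mathrm{Pic}(Z_F^\circ)=0$. A monomial is a unit at $\xi$ exactly when it lies in $F_0^{\rm gp}$, and it is then a unit on all of $Z_\eta$. This gives the first formula.

A line bundle on $Z_{F,\eta}$ is given by a Cartier divisor supported on the boundary. At $\xi$ this is the divisor of a monomial, by (D). Every boundary component of $Z_{F,\eta}$ passes through $\xi$, so the two divisors agree everywhere. This gives the second formula.

Otherwise, write $\Psi=\Psi_1\cup\Psi_2$ with smaller downward closed sets, put $\Psi_3=\Psi_1\cap\Psi_2$, and use induction. A unit on $Z_{\Psi,\eta}$ has the same monomial factor on both pieces, as one sees on $Z_{F_0}$. The remaining factors agree on $Z_{\Psi_3}$ by flatness, so they glue. For line bundles, Milnor patching gives an exact sequence
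$$\mathcal O(Z_{\Psi_1,\eta})^*\times\mathcal O(Z_{\Psi_2,\eta})^*\to\mathcal O(Z_{\Psi_3,\eta})^*\to\mathrm{Pic}(Z_{\Psi,\eta})\to0.$$
The first map is surjective by the formula for units, because units lift along surjections of local rings. This proves (5.1).

Steps 1 and 2 give $H^0(Z_\eta,M^{\rm gp})=\mathcal O(Z)^*\times Q^{\rm gp}=M_x^{\rm gp}$, and $H^1(Z_\eta,M^{\rm gp})=H^1(Z_\eta,E)=0$. ∎

**Proposition 5.2.**

(a) The restriction $H^1(X_T,M^{\rm gp})\to H^1(X_\eta,M^{\rm gp})$ is bijective.

(b) A class on $X_T$ that is bounded on $X_{\bar\eta}$ becomes bounded on the closed fibre after enlarging $P$.

(c) Every $z\in H^1(X_\eta,E)$ with $\mathrm{cl}(z_{\bar\eta})=0$ extends to some $\tilde z\in H^1(X_T,E)$ with $\mathrm{cl}(\tilde z_t)=0$.

*Proof.* Part (a) follows from Lemma 5.1.

(b) Choose finitely many generators of $P$, and a model $P'\supset P$ containing $p-\epsilon$ for each generator $p\notin\mathbb N\epsilon$. For $u:P'\to\mathbb N$, let $V_u\subset\mathrm{Ev}(X_T)$ be the part where $w|_P=u|_P$. By verticality it is finite over $X_T$. It suffices to show that the induced class in $H^1(V_u,\mathbb Z)$ vanishes for every $u$.

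In the notation above, a strict localization of $V_u$ over $x$ is the subscheme of $Z$ defined by $Q\setminus F$. Here $F$ is a face with $F\cap P=P\cap u^{-1}(0)$.

If $u(\epsilon)>0$, then $F\cap P=0$ by the choice of $P'$. The subscheme is then essentially smooth over $k[F]$. So $V_u$ is normal and $H^1(V_u,\mathbb Z)=0$.

If $u(\epsilon)=0$, then $F\cap F_0\in\Phi$, so $F\supset F_0$. The generic fibre of the subscheme is the union of the $Z_{F',\eta}$ with $F'\in\Phi$ and $F'\subset F$. It is nonempty and connected. So $j_*\mathbb Z=\mathbb Z$ on $V_u$, and $H^1(V_u,\mathbb Z)$ injects into $H^1(V_{u,\eta},\mathbb Z)$. This group injects into $H^1(V_{u,\bar\eta},\mathbb Z)$, because the kernel is torsion by a trace argument. Our class vanishes there by hypothesis.

(c) Let $\mathcal K\subset\mathcal R$ be the subsheaf of sections supported on the closed fibre. By Lemma 5.1, $j_*E/E=\mathcal K$, and there is an exact sequence
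$$H^0(X_t,\mathcal K)\xrightarrow{\delta}H^1(X_T,E)\to H^1(X_\eta,E)\to H^1(X_t,\mathcal K).$$
So there is a first obstruction in $H^1(X_t,\mathcal K)$. If it vanishes, there is a second in $\mathrm{NS}(X_t)/c(H^0(X_t,\mathcal K))$. Both groups are finitely generated. Both are unchanged by finite extensions of $\mathfrak o$ and by changes of its log structure.

By Lemma 4.1(c), $\mathrm{Pic}^0(X_{\bar\eta})$ is divisible. Given $m>0$, replace $P_\eta$ by $\frac1mP_\eta$ and $K$ by a suitable finite extension. Then $z=mz'$ with $\mathrm{cl}(z'_{\bar\eta})=0$. Hence the first obstruction is divisible by every $m$, and so it vanishes.

This conclusion applies to $z'$ as well. So the second obstruction of $z$ is also divisible by every $m$, and it vanishes too. ∎

**Corollary 5.3 (part 2).** The map $\varinjlim_P\mathrm{LogPic}(T_P)\to\mathrm{LogPic}(\eta)$ is bijective. The same holds for $\mathrm{LogPic}^0$.

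*Proof.* The family $X_T$ has a section, $f_*M^{\rm gp}=M_T^{\rm gp}$, and $H^1(\eta,M_\eta^{\rm gp})=0$. So sheafification changes nothing over $T$ or over $\eta$. The first claim now follows from (a) and (b).

An algebraically trivial class on $X_{\bar\eta}$ has a reduction as in (c) over a finite extension of $K$. By (c) and (a), its extension is algebraically trivial on the closed fibre. ∎

Every specialization in a noetherian scheme is realized by some $\mathfrak o$ as above. So algebraic triviality is stable under specialization.

## 6. Proof of parts 1 and 4

**The diagonal.** Let $L\in\mathrm{LogPic}(T)$. We must represent the subfunctor $T_0\subset T$ where $L$ vanishes by a finite morphism. The question is local. We may assume that $T$ is noetherian, that $L$ is a torsor, and that a curve section $h:C\to T$ exists.

The diagonal of the log Picard group of a curve is finite [MW, Theorem 4.12.1]. So, by Lemma 3.3, the vanishing locus of $L|_C$ is finite over $T$. It contains $T_0$. Replace $T$ by this locus and localize, so that $L|_C$ has a trivialization $\sigma$.

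Let $\mathcal P$ be the $\mathcal R$-torsor induced by $L$. By Lemma 4.1(b) and (B), the map $f_*\mathcal P\to h_*(\mathcal P|_C)$ is injective and commutes with every base change. Let $T_1\subset T$ be the open set where the image of $\sigma$ lies in $f_*\mathcal P$. Any two trivializations of $L|_C$ differ by a section from the base, so $T_0\subset T_1$.

Over $T_1$, the resulting section of $\mathcal P$ reduces $L$ to an $E$-torsor $L'$ that is trivial on $C$. By Lemma 4.1(a) and (B), its image in $R^1f_*\overline E$ vanishes. By (4.4), $L'$ is a section $N$ of $\mathrm{Pic}_{X/S}$.

After any base change, a trivialization of $L$ induces the chosen section of $\mathcal P$ on $C$, hence on $X$. It therefore trivializes $L'$. Thus $T_0$ is the locally closed subscheme $\{N=0\}$ of $T_1$, with the induced log structure. By Proposition 5.2(a), it is stable under specialization in $T$. So it is closed, and the diagonal is finite.

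**The cover.** Let $T$ be affine and log smooth over $S$, and let $\alpha$ be a fibrewise bounded $\overline M^{\rm gp}$-torsor on $X_T$. Its lifts to $M^{\rm gp}$-torsors form a $\mathbb G_m$-gerbe. This gerbe commutes with every base change $V\to T$, strict or not, since any morphism of $\mathbb G_m$-gerbes is an equivalence.

By (C), choose a smooth atlas $U_{T,\alpha}$ of its Weil restriction, and give it the log structure of $T$. Let $U$ be the disjoint union of these atlases over all isomorphism classes of pairs $(T,\alpha)$. The universal lifts give a map $U\to\mathrm{LogPic}$. By the result on the diagonal, it is representable and locally of finite presentation.

To prove log smoothness, let $V_0\subset V$ be a strict square-zero thickening, with compatible maps $V_0\to U_{T,\alpha}$ and $V\to\mathrm{LogPic}$. Locally, $V_0\to T$ extends to $V$, and the second map is given by a torsor $L$ extending the given lift of $\alpha$. Write $\overline L$ for the induced $\overline M^{\rm gp}$-torsor. The isomorphism $\overline L\cong\alpha$ over $V_0$ extends uniquely over $V$, by invariance of the étale site. This gives a $V$-point of the Weil restriction. Locally it lifts to the smooth atlas, compatibly with the given map on $V_0$.

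To prove surjectivity, take $L\in\mathrm{LogPic}(V)$ and a geometric point $v$. Locally, $V\to S$ factors as a strict map $V\to T$ followed by a log smooth map. For this, use a smooth atlas of Olsson's stack of fs log structures over $S$ [Ol1]. By Lemma 3.2, $\overline L_v$ extends to a bounded $\alpha$ over an étale neighbourhood of $v$ in $T$. By (B), $\overline L\cong\alpha_V$ near $v$. So $L$ lifts to $U$ étale locally.

If $H^2(X_s,\mathcal O)=0$ for all $s$, then sections of the gerbes deform without obstruction. In that case $U$ is log smooth over $S$. This completes **part 1**.

**The Néron property.** Let $T$ be log regular. Then $X_T$ is log regular, and by verticality its trivial locus is $X_{T^\circ}$. By (D),
$$H^1(X_T,M^{\rm gp})=\mathrm{Pic}(X_{T^\circ}).$$
All these classes are bounded by Lemma 3.1, since $(X_T)^{(1)}$ is normal.

Étale locally on $T$ the family has a section, and then $\mathrm{Pic}_{X/S}(T^\circ)=\mathrm{Pic}(X_{T^\circ})/\mathrm{Pic}(T^\circ)$. By (D), the denominator vanishes after sheafification on $T$. This proves **part 4**.

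## 7. Proof of part 5

Let $\overline{\mathbb G}_{\log}(T)=\Gamma(T,\overline M_T^{\rm gp})$. Given a pairing of lattices $\Lambda\times Y\to\overline{\mathbb G}_{\log}$, let $\mathcal Hom(\Lambda,\overline{\mathbb G}_{\log})^{(Y)}$ be the subsheaf defined by condition (4.5) at all geometric points. Let $\overline Y$ be the image of $Y$ in it.

By [KKN2, Definition 4.1], a sheaf $A$ is a log abelian variety if the following conditions hold.

* **(LA1)** Each geometric fibre is $G_{\log}^{(Y)}/Y$ for a polarizable log 1-motif $Y\to G_{\log}$. Here $G$ is semiabelian with torus $\mathcal Hom(\Lambda,\mathbb G_m)$, and $G_{\log}$ is its pushout along $\mathbb G_m\to\mathbb G_{\log}$. The superscript $(Y)$ imposes (4.5).
* **(LA2)** Étale locally there are a semiabelian scheme $G$, an admissible pairing and an exact sequence
$$0\to G\to A\to\mathcal Hom(\Lambda,\overline{\mathbb G}_{\log})^{(Y)}/\overline Y\to0.$$
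A pairing is admissible if, at each geometric point, its nondegenerate quotient admits a map $\phi$ as in Theorem 4.2.
* **(LA3)** The diagonal is representable by finite morphisms.

Put $A=\mathrm{LogPic}^0$. Condition (LA3) follows from part 1.

### 7.1. The semiabelian part

If $H^2(X_s,\mathcal O)=0$ for all $s$, then $\mathrm{Pic}_{X/S}$ is smooth.

Suppose that $S$ is a $\mathbb Q$-scheme. By (A), the geometric fibres are locally smooth over reduced toric boundaries, so they are Du Bois [KK, Theorem 1.4]. Hence all $R^if_*\mathcal O$ are locally free and commute with base change (Du Bois–Jarraud; see [Ko, §2.5]). For an Artin local ring $(D,\mathfrak m)$ over $S$, the exponential therefore identifies
$$\ker\big(\mathrm{Pic}(X_D)\to\mathrm{Pic}(X_{D/\mathfrak m})\big)=\mathfrak m\otimes_D H^1(X_D,\mathcal O).$$
This functor preserves surjections. So $\mathrm{Pic}_{X/S}$ is smooth along its zero section.

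From now on assume this smoothness, and put $G=\mathrm{Pic}^0_{X/S}$. Locally on $S$, choose an étale neighbourhood $U$ of the zero section that is a smooth $S$-scheme of finite type with connected fibres (EGA IV 15.6.5). The difference map $U\times_SU\to\mathrm{Pic}_{X/S}$ is smooth with image $G$. So $G$ is open, smooth and of finite type.

It is separated, since it embeds in $\mathrm{LogPic}$. By Lemma 4.1(c), it is locally quasi-finite over $\mathrm{Pic}^0_{C/S}$, which is a scheme [BLR, §9.4]. Hence $G$ is, étale locally on $S$, a semiabelian scheme.

**Lemma 7.1.** Let $T$ be a log scheme over $S$.

(a) Near any geometric point $t$, every $\beta\in H^1(X_T,\overline E)$ lifts to a class $z\in H^1(X_T,E)$ with $\mathrm{cl}(z_t)=0$.

(b) For $z\in H^1(X_T,E)$, the locus where $\mathrm{cl}(z_t)=0$ is open.

*Proof.* We may assume that $T$ is noetherian.

(a) Let $\mathcal M$ be the Weil restriction of the $\mathbb G_m$-gerbe of lifts of $\beta$. Over the Artin quotients of $\mathcal O^{\rm sh}_{T,t}$, a chart splits $E\to\overline E$. So over these quotients $\mathcal M$ is the Picard stack. It is smooth there at the point $z_t$ corresponding to the trivial bundle. By the local criterion of flatness, $\mathcal M\to T$ is smooth at $z_t$. It therefore has an étale local section through $z_t$.

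(b) On a stratum where $\overline M_T$ is locally constant, $E$ splits étale locally on the base. The locus is open in such a stratum, because $G$ is open. So the locus is constructible, and it remains to prove stability under generization.

Assume that $T$ is strictly local, with closed point $t$, chart $P=\overline M_{T,t}$ and $\mathrm{cl}(z_t)=0$. For $m>0$, adjoining $\frac1mP$ gives a finite surjection $T'\to T$ with $T'$ strictly local. Over $T'$, the image of $z$ in $H^1(\overline E)$ has the form $m\beta'$. Lift $\beta'$ to $z'$ as in (a).

Then $z-mz'$ is the class of a line bundle. It is algebraically trivial on the closed fibre, hence on all fibres. So on every geometric fibre, $\mathrm{cl}(z)$ is divisible by every $m$. Since $\mathrm{NS}$ is finitely generated, it is zero. ∎

Reductions to $E$ extend from a fibre to a neighbourhood by (B). So Lemma 7.1(b) shows that $A$ is open in $\mathrm{LogPic}$. By §5 it is also closed.

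### 7.2. Condition (LA2)

Fix a geometric point $s$ of $S$, and put $Y=Y_s$ and $\Lambda=\Lambda_s$. We shrink $S$ freely around $s$, and fix a curve section $h:C\to S$.

*The periods form a sheaf generated by $Y$.* By Lemma 7.1(b), the groups $Y_t$ are the stalks of a subsheaf $\mathcal Y\subset f_*\mathcal R$. It is constructible, being a subsheaf of the constructible sheaf $h_*\mathcal R$.

Its generization maps are surjective. To see this, work over $T$ as in §5, and take a period $y_\eta$, defined over $K$ after a finite extension. By Proposition 5.2(c), $\delta y_\eta$ extends to a class $z$ with $\mathrm{cl}(z_t)=0$. By Proposition 5.2(a), $z$ dies in $H^1(X_T,M^{\rm gp})$. So $z=\delta y$ with $y_t\in Y_t$. Since $\delta$ is injective, $y$ restricts to $y_\eta$.

After shrinking $S$, we therefore have a surjection $Y\to\mathcal Y$ from the constant sheaf.

*The tropical part.* After shrinking $S$ again, contraction of edges gives surjections $H_1(\Gamma_s)\to H_1(\Gamma_t)$. Monodromy on a nodal curve is compatible with these contractions [MW, §4.9]. So restriction to $C$ defines a map of sheaves on log schemes over $S$,
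$$\mu:R^1f_*\overline E\to\mathcal Hom(H_1(\Gamma_s),\overline{\mathbb G}_{\log}).$$
It is injective by Lemma 4.1(a) and (B). The map $\mu\partial$ pairs $H_1(\Gamma_s)$ with $Y$.

By Theorem 4.2 and the surjectivity of $Y\to Y_t$, the kernel of $H_1(\Gamma_s)\twoheadrightarrow\Lambda_t$ is the left kernel of this pairing at $t$. The left kernel at $s$ pairs to zero near $s$. So we obtain a pairing $\Lambda\times Y\to\overline{\mathbb G}_{\log}$ whose nondegenerate quotient at each $t$ is $\Lambda_t\times Y_t$. It is admissible by Theorem 4.2.

Let $\mathcal B\subset R^1f_*\overline E$ be the subsheaf of fibrewise bounded classes. We claim that
$$\mu:\mathcal B\xrightarrow{\ \sim\ }\mathcal Hom(\Lambda,\overline{\mathbb G}_{\log})^{(Y)}.$$
The image lies in the right side by Lemma 4.4. Conversely, a germ at $t$ of the right side kills the left kernel of the pairing, so it factors through $\Lambda_t$. It defines a class on $X_t$, which is bounded by Lemma 4.4. By Lemma 3.2(c) and (a), this class extends to a section of $\mathcal B$ near $t$. This proves the claim.

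*The exact sequence.* Let $\widetilde A\subset R^1f_*E$ consist of the classes that are fibrewise bounded with $\mathrm{cl}=0$. Lemma 7.1, (4.3), (4.4) and the extension of reductions give exact sequences
$$0\to G\to\widetilde A\to\mathcal B\to0,\qquad0\to\mathcal Y\to\widetilde A\to A\to0. \tag{7.1}$$
The composite $\mathcal Y\to\mathcal B$ is injective with image $\overline Y$. Dividing by $\mathcal Y$ gives (LA2).

### 7.3. Condition (LA1)

Now let $S=s$, and choose $C$ as in Lemma 4.1(c). The map $\mathcal Hom(\Lambda,\mathbb G_m)\to G$ is a closed immersion, because its composite to $\mathrm{Pic}^0_C$ is one by Lemma 4.1(a). Its image is the maximal torus, since the cocharacter lattice of that torus is isomorphic to $H^1(X,\mathbb Z)$ [Ge].

The natural maps from $G$ and from $H^1(X,\mathbb Z)\otimes\mathbb G_{\log}$ give a map $G_{\log}^{(Y)}\to\widetilde A$. By (7.1) it is an isomorphism. So $A=G_{\log}^{(Y)}/Y$ for the log 1-motif $\delta:Y\to G_{\log}$. It remains to polarize this 1-motif.

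Let $B$ be the abelian quotient of $G$, and let $v:Y\to B$ be the induced map. In terms of biextensions, a polarization ([KKN2, 2.8]; cf. [FC, Chapters II–III]) is given by a map $\phi$ as in Theorem 4.2 and a polarization of $B$, with symmetric biextension $\mathcal Q$. They must satisfy two conditions.

1. The pushout of $G$ along $\phi(y')$ is $\mathcal Q^{-1}(-,vy')$.
2. The resulting logarithmic trivializations $\phi(y')(\delta y)$ of $\mathcal Q^{-1}(vy,vy')$ are symmetric in $y$ and $y'$.

Consider first the curve $C$. Here $B$ is the Jacobian of the normalization. For the theta polarization, $\mathcal Q^{-1}$ is the Deligne pairing $\langle-,-\rangle_{\rm Del}$. The pushout of $\mathrm{Pic}^0_C$ along a cycle $\gamma$ is
$$N\mapsto\bigotimes_e\operatorname{Hom}(N_{p_e},N_{q_e})^{\otimes\gamma_e}=\langle N,\mathcal O(D_\gamma)\rangle_{\rm Del}.$$
By (4.1), condition 1 holds with $\phi=\mathrm{id}$.

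For divisors $D,D'$ supported on the points $p_e,q_e$, the local coordinates give a trivialization $[D,D']$ of $\langle\mathcal O(D),\mathcal O(D')\rangle_{\rm Del}$. By (4.1), the trivialization in condition 2 is
$$[D_y,D_{y'}]\cdot\prod_e\varpi_e^{y_ey'_e}.$$
The symbol $[D,D']$ is bimultiplicative up to sign. It is symmetric for two distinct points. For $D=D'$ a single point it is symmetric up to sign, since an involution of a line is $\pm1$. So condition 2 holds up to sign. It holds exactly after doubling both $\phi$ and the polarization.

Restriction to $C$ is a morphism from the log 1-motif of $X$ to that of $C$. It has finite kernel on the semiabelian parts, hence on their abelian quotients. So twice the theta polarization pulls back to a polarization of $B$. Conditions 1 and 2 pull back as well. The resulting lattice map is twice the map $\phi$ of (4.2), and it has the required properties by Theorem 4.2.

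This proves (LA1), and completes the proof of the Main Theorem. ∎

## References

* [ACGM] D. Abramovich, Q. Chen, W. Gillam, S. Marcus, *The evaluation space of logarithmic stable maps*, arXiv:1012.5416.
* [ACMW] D. Abramovich, Q. Chen, S. Marcus, J. Wise, *Boundedness of the space of stable logarithmic maps*, J. Eur. Math. Soc. 19 (2017).
* [BLR] S. Bosch, W. Lütkebohmert, M. Raynaud, *Néron Models*, Springer, 1990.
* [FC] G. Faltings, C.-L. Chai, *Degeneration of Abelian Varieties*, Springer, 1990.
* [FN1] T. Fujisawa, C. Nakayama, *Geometric polarized log Hodge structures with a base of log rank one*, arXiv:1811.08254.
* [FN2] T. Fujisawa, C. Nakayama, *Geometric polarized log Hodge structures for semistable families*, arXiv:2307.03961.
* [Ge] T. Geisser, *The affine part of the Picard scheme*, Compos. Math. 145 (2009).
* [HL] U. Hartl, W. Lütkebohmert, *On rigid-analytic Picard varieties*, J. reine angew. Math. 528 (2000).
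* [HMOP] D. Holmes, S. Molcho, G. Orecchia, T. Poiret, *Models of Jacobians of curves*, arXiv:2007.10792.
* [HR] J. Hall, D. Rydh, *Coherent Tannaka duality and algebraicity of Hom-stacks*, Algebra Number Theory 13 (2019).
* [Is] S. Ishiro, *Local log-regular rings vs. toric rings*, arXiv:2209.04828.
* [Ka] K. Kato, *Toric singularities*, Amer. J. Math. 116 (1994).
* [KK] J. Kollár, S. Kovács, *Log canonical singularities are Du Bois*, J. Amer. Math. Soc. 23 (2010).
* [KKN1] T. Kajiwara, K. Kato, C. Nakayama, *Analytic log Picard varieties*, Nagoya Math. J. 191 (2008).
* [KKN2] T. Kajiwara, K. Kato, C. Nakayama, *Logarithmic abelian varieties*, Nagoya Math. J. 189 (2008).
* [KKN3] T. Kajiwara, K. Kato, C. Nakayama, *Logarithmic abelian varieties*, Part IV, Nagoya Math. J. 219 (2015); Part V, Yokohama Math. J. 64 (2018).
* [KKN4] T. Kajiwara, K. Kato, C. Nakayama, *Duals of log abelian varieties*, arXiv:2607.10078.
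* [Kl] S. Kleiman, *The Picard scheme*, in *Fundamental Algebraic Geometry*, AMS, 2005.
* [Ko] J. Kollár, *Families of Varieties of General Type*, Cambridge University Press, 2023.
* [Li] S. Li, *On rigid varieties with projective reduction*, J. Algebraic Geom. 29 (2020).
* [MW] S. Molcho, J. Wise, *The logarithmic Picard group and its tropicalization*, Compos. Math. 158 (2022).
* [Og] A. Ogus, *Lectures on Logarithmic Algebraic Geometry*, Cambridge University Press, 2018.
* [Ol1] M. Olsson, *Logarithmic geometry and algebraic stacks*, Ann. Sci. École Norm. Sup. 36 (2003).
* [Ol2] M. Olsson, *Semistable degenerations and period spaces for polarized K3 surfaces*, Duke Math. J. 125 (2004).
* [Ts] T. Tsuji, *Saturated morphisms of logarithmic schemes*, Tunisian J. Math. 1 (2019).
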